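\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\spp{\varsigma}
\newcommand\un{\mathsf e}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\St{\mathcal S}
\newcommand\Ed{\mathcal E}
\newcommand\Gm{\mathcal G}
\newcommand\en{\operatorname{en}}
\newcommand\supp{\operatorname{supp}}
\newcommand\AG{\operatorname{AG}}
\newcommand\IIone{\mathrm{II}_1}
\newcommand\ray{\mathit{ray}}
\newcommand\canopy{\mathit{canopy}}

\begin{document}

\title{The modal logic of measured groupoids and the monadic theory of unimodular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quantale semantics of Marcelino and Resende is applied to measured groupoids, and thereby to measured foliations and to von Neumann algebras with a Cartan subalgebra. The language is a $\mu$-calculus with converse and counting, which contains PDL and CTL. We prove that all the equivalence relations of type $\IIone$ have the same logic, that this logic is decidable and \textsc{ExpTime}-complete, and that it is not the logic of any class of Kripke frames. More generally, the measures that finitely many formulas can simultaneously have form a computable finite union of relatively open rational polytopes. From this we deduce an analogue of Rabin's tree theorem for invariant measures: it is decidable whether a monadic second-order property holds almost surely in every unimodular random tree, and the possible probabilities of such properties can be computed exactly.
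\end{abstract}

\section{Introduction}\label{sec:intro}

A Kripke structure $(W,R)$ amounts to the choice of an element of the quantale $\wp(W\times W)$ of binary relations. Marcelino and Resende \cite{MR} observed that modal formulas, including those of PDL and CTL, keep their meaning in any stably supported quantale with a chosen element $\alpha$. Formulas denote elements below the unit $e$, and possibility is computed from the support $\spp$, an abstract domain operation:
\[v(\lozenge\varphi)=\spp(\alpha\,v(\varphi))\;.\]
Since \'etale groupoids give rise to such quantales \cite{Res}, they proposed to interpret modal logic in foliations and operator algebras, but they left these examples unexplored. The purpose of this paper is to determine the logic that results in the measurable setting.

A measured groupoid $G$ has a quantale $Q(G)$ of measurable sets of arrows modulo null sets. If $G$ is an equivalence relation, the elements below $e$ are the projections of a Cartan subalgebra of the von Neumann algebra of $G$ \cite{FM}. For instance, the Kronecker foliation of the torus induces an irrational rotation on a transversal circle, and the algebra of this rotation is the hyperfinite factor of type $\IIone$. We interpret in $Q(G)$ a language with Boolean connectives, converse, counting modalities and arbitrary fixed points.

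\paragraph{Finite von Neumann algebras.}
An invariant probability measure, or trace, has logical consequences. Consider the following two statements about an accessibility relation.
\begin{enumerate}
\item Every world has exactly one successor and at most one predecessor, and some worlds have no predecessor.
\item Every world has exactly one successor, and there is no infinite backward path.
\end{enumerate}
Both hold in the natural numbers, and neither holds in a finite structure. A trace rules out the first, which describes a proper isometry. But it allows the second: take sets of measures $\frac12,\frac14,\frac18,\ldots$ and fold each of them two-to-one onto the next.

We shall prove that all the equivalence relations of type $\IIone$ validate the same formulas, namely those that are valid in all probability measure preserving groupoids. This logic $\Lambda_{\IIone}$ is \textsc{ExpTime}-complete. It lies strictly between the logics of countable and of finite Kripke structures, and it is Kripke incomplete. The properly infinite types give back the logic of Kripke structures. Behind these facts is a quantitative result (Theorem~\ref{thm:main}): the possible traces of finitely many given formulas form a convex set that is described by a computable Boolean combination of rational linear inequalities.

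Over arbitrary Kripke structures, the $\mu$-calculus with converse and counting was decided in \cite{BLMV}. Over finite ones, the $\mu$-calculus with converse was decided in \cite{Boj}, and statement~2 is a variant of its familiar axiom of infinity. Measure algebras have been used as models of S4 \cite{FD,Lando}, and recently of an infinitary modal logic intended for ergodic theory \cite{BGM}. Other Kripke incomplete logics of complete Boolean algebras with completely additive operators are constructed in \cite{Hol}.

\paragraph{Unimodular random trees.}
In probability theory the counterpart of a trace is unimodularity, or the mass transport principle \cite{AL}. Unimodular random trees include the local limits of finite trees and of regular graphs of large girth, the invariant percolations on regular trees, and the stationary processes on free groups. Many of their properties, such as the existence of an infinite cluster or of a perfect matching, or having a given finite number of ends, can be expressed in monadic second-order logic (MSO). A typical theorem about such a property is H\"aggstr\"om's \cite{Hag}: an invariant percolation on the $d$-regular tree has an infinite cluster with positive probability if its edge density is at least $2/d$, and this bound is sharp.

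We shall see that all the statements of this form can be decided by one algorithm (Theorem~\ref{thm:mso}). Given MSO formulas $\theta_1(x),\ldots,\theta_k(x)$, it computes the set of the vectors
\[\bigl(\mathbb P[T\models\theta_1(o)],\ldots,\mathbb P[T\models\theta_k(o)]\bigr)\;,\]
where $(T,o)$ ranges over all the unimodular random marked trees. No bound on the degrees, or on their expectation, is assumed. In particular, every MSO property of invariant percolation has rational density thresholds.

Rabin's theorem \cite{Rabin} decides whether some tree has a given property, whereas here the property has to carry an invariant measure. For a single fixed measure, that of coin tossing, the probability of an MSO property was computed in \cite{NPS}, and adding a probability quantifier over branches makes MSO undecidable \cite{BKS}. For local constraints on a free group, the existence of an invariant measure is a finite linear problem, and it implies that of a finite model \cite{Bowen}. Statement~2 shows that this implication fails for MSO.

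\paragraph{Overview.}
Least fixed points are certified by ordinal signatures, as in \cite{SE}. Counting constraints are turned into linear equations between the frequencies of local configurations, as in \cite{Bowen,PH}. Here the configurations contain ordinals, so that there are infinitely many equations, and what we need is a summable nonnegative solution. (Linear programs that are finite up to permutations of unordered data are studied in \cite{GHL}.)

Two ideas make this problem finite. The first is that a solution of the finitely many equations obtained by forgetting the ordinals can be lifted to an exact signed solution whose negative part is arbitrarily small. This sharpens the approximate averaging that is known to follow from Ramsey's theorem \cite{Moore}. The negative part can then be repaired by further lifts, at a geometrically decreasing cost. The second idea is that the repairs can be made with well-ordered data precisely when one player wins a certain game, whose moves are solutions of finite linear programs. Its winning condition resembles the size-change criterion for termination \cite{LJB}.

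In \S\ref{sec:prel} we collect the background. The semantics and its ordinal certificates are described in \S\ref{sec:sem}. In \S\ref{sec:weights} we pass to linear equations and prove the lifting lemma. Finally, in \S\ref{sec:constr} we introduce the game, construct the models, and derive the results stated above.

\section{Preliminaries}\label{sec:prel}

General references for this section are \cite{FM,AL,GTW}.

\paragraph{Measured groupoids.}
A \emph{measured groupoid} is a standard Borel groupoid $G$, whose domain map $d:G\to X$ onto the space of units has countable fibres, together with a probability measure $m$ on $X$ for which the saturation of every null set is null. We write $g^*$ for the inverse of $g$, we compose from left to right, and we extend $m$ to $G$ by
\[m(A)=\int_X|A\cap d^{-1}(x)|\,dm(x)\;.\]
By the Lusin--Novikov theorem, $G$ is a countable union of Borel sets on which the domain and codomain maps are injective. In particular, the fibres of $d$ can be enumerated in a Borel way. Every null set of arrows lies over an invariant null subset of $X$, and we shall freely discard countably many such subsets.

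The Borel subsets of $G$ modulo null sets form a complete Boolean algebra $Q(G)$, in which every join is attained on a countable subfamily. With pointwise product and inverse, unit $e=X$ and support $\spp A=d(A)$, it is a stably supported quantale in the sense of \cite{MR,Res}.

We say that $G$ is \emph{pmp} (probability measure preserving) if $m(A^*)=m(A)$ for all $A$, that it is \emph{principal} if it is an equivalence relation, and that it is \emph{ergodic} if every invariant Borel subset of $X$ is null or conull. A principal ergodic groupoid is of \emph{type $\IIone$} if it is pmp and $m$ has no atoms. It is \emph{properly infinite} (of type $\mathrm I_\infty$, $\mathrm{II}_\infty$ or III) if no probability measure equivalent to $m$ makes it pmp. In the latter case $X$ can be partitioned into countably infinitely many Borel sets, any two of which are matched by a Borel bijection whose graph lies in $G$.

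\paragraph{Unimodularity.}
A \emph{marked graph} is a connected locally finite simple graph with finitely many unary predicates on its vertices and directed edges. A random rooted marked graph $(T,o)$ is \emph{unimodular} if
\[\mathbb E\sum_{x}f(T,o,x)=\mathbb E\sum_{x}f(T,x,o)\]
for every nonnegative Borel function $f$ of isomorphism classes of doubly rooted marked graphs. We use the following facts from \cite[\S\S3, 9]{AL}. In a locally finite marked Borel graph whose edges lie in a principal pmp groupoid, the component of a random point is unimodular, and every unimodular law arises in this way. The universal cover of a unimodular graph is unimodular. On a regular tree, and on the Cayley diagram of a group, the unimodular markings correspond to the automorphism invariant ones.

\paragraph{Fixed points, automata and games.}
We use the standard evaluation game for fixed point formulas, in which the verifier wins an infinite play if the outermost variable that is regenerated infinitely often is bound by $\nu$. Parity games are determined, and the winning region of a player is a nested fixed point of her controllable predecessor operator, with one level for each priority \cite{GTW}. A nondeterministic B\"uchi automaton with $n$ states can be converted into a deterministic parity automaton with $2^{O(n\log n)}$ states and $O(n)$ priorities \cite{Pit}. We also need the following form of Rabin's theory.

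\begin{theorem}[\cite{Wal,JL}]\label{thm:wal}
Every MSO sentence about rooted trees with labelled nodes and arbitrary branching can be effectively translated into a formula that holds at the roots of the same trees, and that belongs to the $\mu$-calculus whose modalities are ``at least $n$ children satisfy'' and their duals.
\end{theorem}

\section{Quantale semantics of the $\mu$-calculus}\label{sec:sem}

\paragraph{Formulas and models.}
Our formulas will denote sets of arrows, so that propositions and accessibility elements are treated alike. Let $\Pi$ be a finite set of symbols that contains a distinguished symbol $\un$. The \emph{formulas} are generated from variables $Z$ and literals $p,\neg p$ ($p\in\Pi$) by
\[\varphi\wedge\psi,\quad\varphi\vee\psi,\quad\varphi^*,\quad
\exists_n\varphi,\quad\forall_n\varphi,\quad\exists'_n\varphi,\quad\forall'_n\varphi,\quad
\mu Z.\varphi,\quad\nu Z.\varphi\;,\]
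where $n\ge1$ is written in unary. Distinct binders use distinct variables. The negation of a closed formula is defined by De Morgan duality, with $\neg(\varphi^*)=(\neg\varphi)^*$.

\begin{definition}
A \emph{network} is a set $D$ of \emph{arrows} with an involution $g\mapsto g^*$, a subset $X$ of \emph{units} that are fixed by the involution, a retraction $d:D\to X$, and sets $v(p)\subset D$ for $p\in\Pi$, with $v(\un)=X$.

An arrow $g$ satisfies $\varphi^*$ if $g^*$ satisfies $\varphi$. It satisfies $\exists_n\varphi$ if at least $n$ arrows in its \emph{scope} satisfy $\varphi$, and $\forall_n\varphi$ if fewer than $n$ arrows in its scope fail to satisfy $\varphi$. Here the scope of $g$ is its fibre $d^{-1}(d(g))$. The primed modalities are interpreted likewise, with $g$ removed from the scope. Literals, connectives and fixed points have their usual meaning in $\wp(D)$.
\end{definition}

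In the definitions and proofs that follow, a statement about $\exists_n$ or $\forall_n$ and scopes applies also to the primed modality.

\begin{definition}
A \emph{model} on a measured groupoid $G$ is a network given by Borel sets $D$ and $v(p)$, where $X\subset D=D^*\subset G$. The above operations act monotonically on the complete Boolean algebra $\{a\in Q(G)\mid a\le D\}$. Computing the fixed points in this algebra, we obtain a \emph{value} $v(\varphi)\in Q(G)$ for each closed formula. The \emph{trace} of $\varphi$ is
\[\tau(\varphi)=m(e\wedge v(\varphi))\;.\]
The \emph{logic} $\Lambda(G)$ consists of the closed formulas that have trace $1$ in all the models on $G$.
\end{definition}

For a closed formula $a$, regarded as an accessibility element, put
\begin{align*}
\langle a\rangle_n\varphi&=\un\wedge\exists_n\bigl(a\wedge(\exists_1(\un\wedge\varphi))^*\bigr)\;,\\
[a]\varphi&=\un\wedge\forall_1\bigl(\neg a\vee(\exists_1(\un\wedge\varphi))^*\bigr)\;,
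\end{align*}
and $\langle a\rangle=\langle a\rangle_1$. Thus $\langle a\rangle_n\varphi$ says that at least $n$ arrows of $a$ lead to $\varphi$. If $v(\varphi)\le e$ then
\[v(\langle a\rangle\varphi)=\spp(v(a)v(\varphi))\;,\]
which is the clause of \cite{MR}. The interpretations of PDL and CTL given there are obtained from the usual fixed point definitions, such as $\AG\varphi=\nu Z.\,\varphi\wedge[a]Z$. The countable Kripke structures are the models on pair groupoids $W\times W$, where every point of $W$ has positive measure.

\paragraph{Rankings.}
Let $\Sigma$ be the set of occurrences of subformulas in a finite list of formulas. For $\psi\in\Sigma$ let $\kappa(\psi)$ be the number of $\mu$-binders that properly enclose $\psi$. A \emph{label} $\ell$ over a linear order $L$ consists of a set of symbols from $\Pi$ and of elements
\[\ell(\psi)\in L^{\kappa(\psi)}\cup\{\infty\}\qquad(\psi\in\Sigma)\;.\]
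Tuples are ordered lexicographically, with $\infty$ on top. We write $r|_j$ for the first $j$ coordinates of $r$, and $\infty|_j=\infty$.

\begin{definition}
A \emph{ranking} of a network assigns to each arrow $g$ a label $\ell_g$ over $\omega_1$, whose symbols are those that $g$ satisfies, in such a way that the following conditions hold whenever $r=\ell_g(\psi)\ne\infty$.
\begin{enumerate}
\item[(R1)] If $\psi$ is a literal, it is true of the symbols of $\ell_g$.
\item[(R2)] If $\psi$ is $\chi_1\wedge\chi_2$ (resp.\ $\chi_1\vee\chi_2$), then $\ell_g(\chi_i)\le r$ for both (resp.\ some) $i$.
\item[(R3)] If $\psi$ is $\mu Z.\chi$ or $\nu Z.\chi$, then $\ell_g(\chi)|_{\kappa(\psi)}\le r$.
\item[(R4)] If $\psi$ is a variable bound by $\nu Z.\chi$, then $\ell_g(\chi)\le r|_{\kappa(\chi)}$. If it is bound by $\mu Z.\chi$, then $\ell_g(\chi)<r|_{\kappa(\chi)}$.
\item[(R5)] If $\psi$ is $\exists_n\chi$, at least $n$ arrows $h$ in the scope of $g$ have $\ell_h(\chi)\le r$.
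\item[(R6)] If $\psi$ is $\forall_n\chi$, fewer than $n$ arrows $h$ in the scope of $g$ have $\ell_h(\chi)>r$.
\item[(R7)] If $\psi$ is $\chi^*$, then $\ell_{g^*}(\chi)\le r$.
\end{enumerate}
We write $T(\psi)=\{g\mid\ell_g(\psi)\neq\infty\}$.
\end{definition}

The next lemma is a measurable version of the signature argument of \cite{SE}.

\begin{lemma}\label{lem:rank}
Let $\varphi$ be a closed formula.
\begin{enumerate}
\item For any ranking of a network, the arrows in $T(\varphi)$ satisfy $\varphi$.
\item Off an invariant null set, every model has a Borel ranking with countably many labels for which $T(\varphi)$ represents $v(\varphi)$.
\item In any model, $v(\varphi)$ agrees almost everywhere with the set of arrows that satisfy $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. In the evaluation game the verifier chooses the witnesses provided by (R1)--(R7), so that all the positions $(g,\psi)$ visited have $\ell_g(\psi)\ne\infty$. She wins the finite plays. In an infinite play, let $Z$ be the outermost variable that is regenerated infinitely often, and let $\chi$ be its body. Eventually the play stays within $\chi$, and from then on the first $\kappa(\chi)$ coordinates of $\ell_g(\psi)$ never increase. If $Z$ were bound by $\mu$ they would decrease infinitely often, which is impossible.

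2. We use induction on $\varphi$, treating free variables as symbols with Borel values. For literals, connectives and modalities, keep the rankings of the immediate subformulas, apply the operation to their sets $T$, and give $\varphi$ the empty tuple on the resulting set. For $\varphi=\nu Z.\chi$, interpret $Z$ by a representative $A$ of $v(\varphi)$ and rank $\chi$. After discarding a null set we have $T(\chi)=A$, so (R3) and (R4) hold with $T(\varphi)=A$.

For $\varphi=\mu Z.\chi$, choose rankings $\ell^\beta$ for $\chi$ by recursion on $\beta$, interpreting $Z$ at stage $\beta$ by $A_\beta=\bigcup_{\gamma<\beta}T^\gamma(\chi)$. These sets represent the approximants of the least fixed point. Hence $A_{\beta_0}$ represents $v(\varphi)$ for some countable $\beta_0$, and we put $T(\varphi)=A_{\beta_0}$. For $\psi$ within $\chi$ define
\[\ell_g(\psi)=(\beta,\ell^\beta_g(\psi))\;,\]
where $\beta<\beta_0$ is least such that $\ell_g^\beta(\psi)\ne\infty$, and put $\ell_g(\psi)=\infty$ if there is no such $\beta$. Each witness used at stage $\beta$ now has either its old tuple prefixed by $\beta$, or a tuple that starts with a smaller ordinal. So the conditions satisfied by $\ell^\beta$ are preserved. The new instance of (R3) is clear. For (R4), if $\ell^\beta_g(Z)\ne\infty$ then $g\in A_\beta$, and thus $\ell_g(\chi)<(\beta)$.

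3. Apply 1 and 2 to both $\varphi$ and $\neg\varphi$.
\end{proof}

\section{Stars and weights}\label{sec:weights}

Fix closed formulas $\varphi_1,\ldots,\varphi_k$. From now on $\Sigma$ refers to the list of these formulas and their negations. Let $N$ be one plus the sum of $n+1$ over all the occurrences of modalities in $\Sigma$, where $n$ is the index of the modality.

\paragraph{Basic definitions and properties.}
A family of labels is \emph{coherent} if it satisfies (R1)--(R6) when regarded as a single fibre. An \emph{edge} is a pair $b=(\ell,\ell')$ of labels without the symbol $\un$ that satisfy (R7) when placed on mutually inverse arrows. Its reverse is $b^*=(\ell',\ell)$.

\begin{definition}
A \emph{star} $s$ consists of a label $\ell_0$ and a list of edges $b_i=(\ell_i,\ell_i')$, $1\le i\le j<N$, each of which is declared either \emph{paired} or \emph{loose}, such that:
\begin{enumerate}
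\item the family $(\ell_0,\ldots,\ell_j)$ is coherent;
\item $\ell_0$ has the symbol $\un$, and satisfies (R7) when placed on a unit;
\item for each $i\le k$ exactly one of $\ell_0(\varphi_i)$ and $\ell_0(\neg\varphi_i)$ differs from $\infty$.
\end{enumerate}
The \emph{demands} of $s$ are the labels $\ell'_i$ of its loose edges. We say that $s$ \emph{accepts} a label $\ell$ if $(\ell_0,\ldots,\ell_j,\ell)$ is coherent and, for every $\psi=\forall_n\chi$ in $\Sigma$,
\begin{equation}\label{eq:accept}
\ell(\chi)\le\min_{0\le i\le j}\ell_i(\psi)\le\ell(\psi)\;.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:accept}
The family $(\ell_0,\ldots,\ell_j)$ remains coherent when any family of labels accepted by $s$ is added to it.
\end{lemma}

\begin{proof}
Each member satisfies (R1)--(R6) in the family formed by itself and the original members. Adding more members preserves (R1)--(R5). By (\ref{eq:accept}), an added label is never one of the exceptions counted in (R6), for any member of the enlarged family.
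\end{proof}

Let $\St(L)$ and $\Ed(L)$ be the sets of stars and of edges over $L$. For a set $Y$ we denote by $\RR[Y]$ the space of finitely supported real functions on $Y$, written as linear combinations, with the $\ell^1$ norm. The \emph{mass} of a function is the sum of its values, and $f^-=\max(-f,0)$. Define the \emph{boundary} of a star by
\[\partial s=\sum_{b_i\text{ paired}}(b_i-b_i^*)\in\RR[\Ed(L)]\;.\]
This extends to a bounded linear map on summable functions.

\begin{definition}
A \emph{weight} is a summable function $w:\St(\omega_1)\to[0,\infty)$ such that $\partial w=0$, and such that every demand of a star in $\supp w$ is accepted by some star in $\supp w$. We write $\pi(w)\in\RR^k$ for the vector whose $i$th coordinate is the sum of $w$ over the stars with $\ell_0(\varphi_i)\ne\infty$.
\end{definition}

\begin{proposition}\label{prop:toweight}
For every model on a pmp groupoid there is a weight $w$ of mass $1$ such that $\pi(w)=(\tau(\varphi_1),\ldots,\tau(\varphi_k))$.
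\end{proposition}

\begin{proof}
Rank the formulas $\varphi_i$ and $\neg\varphi_i$ as in Lemma~\ref{lem:rank}(2). In each fibre select the following arrows, breaking ties by a Borel enumeration:
\begin{itemize}
\item the unit;
\item for each $\exists_n\chi$ in $\Sigma$, the $n+1$ arrows $h$ with the least values of $\ell_h(\chi)$, or all the arrows if there are fewer;
\item for each $\psi=\forall_n\chi$ in $\Sigma$, an arrow $g$ with the least value of $\ell_g(\psi)$, and the fewer than $n$ arrows $h$ in its scope with $\ell_h(\chi)>\ell_g(\psi)$.
\end{itemize}
Any subset of the fibre that contains the selected arrows is coherent. Indeed, only (R5) needs checking, and the set $\{h\mid\ell_h(\chi)\le r\}$ either is entirely selected or contains $n+1$ selected arrows, of which at most one is outside the scope.

The selected arrows at $x$ define a star $s(x)$. A non-unit $g$ contributes the edge $(\ell_g,\ell_{g^*})$, which is declared paired if $g^*$ is also selected, and loose otherwise. By the previous paragraph and the third selection rule, $s(x)$ accepts the label of every unselected arrow at $x$.

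Put $w(s)=m\{x\mid s(x)=s\}$. Inversion is a measure preserving bijection between the arrows that contribute a paired edge $b$ and those that contribute the paired edge $b^*$. This says that $\partial w=0$. Only countably many stars occur, so after discarding an invariant null set they all lie in $\supp w$. If $g$ contributes a loose edge, its demand $\ell_{g^*}$ is accepted by $s(d(g^*))$. Hence $w$ is a weight, and it has the required $\pi(w)$.
\end{proof}

\begin{proposition}\label{prop:tomodel}
Let $w$ be a weight of mass $1$ and let $G$ be of type $\IIone$. There is a model on $G$ with $m(D)<\infty$ such that $(\tau(\varphi_1),\ldots,\tau(\varphi_k))=\pi(w)$.
\end{proposition}

\begin{proof}
Partition $X$ into Borel sets $X_s$ of measure $w(s)$, for $s\in\supp w$. A \emph{slot} is a pair $(x,i)$, where $x\in X_s$ and $i$ indexes an edge of $s$. The slots form a finite measure space. A \emph{wiring} is a Borel simple graph whose edges, called wires, lie in $G$, together with a Borel assignment by which each wire $\{x,y\}$ occupies
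\begin{itemize}
\item either two paired slots, at $x$ and at $y$, with mutually reverse edges,
\item or one loose slot, at $x$ say, whose demand is accepted by the star of $y$.
\end{itemize}
No slot may be occupied twice. By invariance of $m$, a wiring has expected degree at most $2N$, so it is locally finite almost everywhere.

Suppose that the vacant slots have positive measure. Choose $s$, $i$ and a non-null $A\subset X_s$ such that $(x,i)$ is vacant for $x\in A$. If these slots are loose, let $B=X_{s'}$, where $s'\in\supp w$ accepts their demand. Otherwise they are paired, with some edge $b$. The paired slots with edge $b$ and those with edge $b^*$ have equal measure because $\partial w=0$, and so do the occupied ones among them because $m$ is invariant. Hence there are $s'$, $i'$ and a non-null $B\subset X_{s'}$ such that $(y,i')$ is a vacant paired slot with edge $b^*$ for all $y\in B$.

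In either case $B$ splits into infinitely many non-null sets, so by ergodicity it meets almost every class of $G$ infinitely often. Therefore the pairs $(x,y)\in G\cap(A\times B)$ with $x\ne y$ that are not yet wires form a non-null set. By the Lusin--Novikov theorem this set contains the graph of a Borel bijection between non-null sets, which we may shrink so as to be disjoint. Adding this graph enlarges the wiring and increases the measure of the occupied slots. We iterate, taking unions at limits. At some countable stage almost all the slots are occupied.

Let $D$ consist of the units and of the wires in both directions. Label the unit $x\in X_s$ by the label $\ell_0$ of $s$. If $\{x,y\}$ occupies $(x,i)$, label $(x,y)$ by $\ell_i$ and $(y,x)$ by $\ell'_i$. Define $v(p)$ from the symbols of the labels. Condition (R7) holds by construction, and the fibres are coherent by Lemma~\ref{lem:accept}. So we have a ranking, and Lemma~\ref{lem:rank}, applied to $\varphi_i$ and $\neg\varphi_i$, gives the traces.
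\end{proof}

\paragraph{Signed solutions.}
Let $[L]^j$ be the set of strictly increasing $j$-tuples in $L$, and let $\delta_i:\RR[[L]^j]\to\RR[[L]^{j-1}]$ be the linear map that deletes the $i$th coordinate. No finitely supported probability measure on $[\QQ]^2$ has equal marginals, since the two coordinates have different means. An arbitrarily small negative part removes this obstruction in all dimensions.

\begin{lemma}\label{lem:spread}
For all $K\ge2$ and $\varepsilon>0$ there are $\lambda_j\in\RR[[\QQ]^j]$, $0\le j\le K$, of mass $1$ and norm at most $1+\varepsilon$, such that $\delta_i\lambda_j=\lambda_{j-1}$ whenever $1\le i\le j$.
\end{lemma}

\begin{proof}
By the Erd\H os--Rado theorem \cite{ER} there is a cardinal $\Omega$ such that every colouring of $[\Omega]^{K-1}$ with continuum many colours is constant on the $(K-1)$-tuples of some infinite set. On $\RR[[\Omega]^K]$ consider the mass functional $M$ and the linear map
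\[\Delta\lambda=(\delta_i\lambda-\delta_1\lambda)_{2\le i\le K}\;.\]
Let $c$ be the norm of the restriction of $M$ to $\ker\Delta$. By the Hahn--Banach theorem this restriction has an extension $H$ of norm $c$ to the whole space. Since $M-H$ vanishes on $\ker\Delta$, it factors linearly through $\Delta$. So there are functions $g_i:[\Omega]^{K-1}\to\RR$, possibly unbounded, such that
\[1-H(x)=\sum_{i=2}^K\bigl(g_i(\delta_ix)-g_i(\delta_1x)\bigr)\qquad(x\in[\Omega]^K)\;.\]
Choose $x$ in a homogeneous set for the colouring $(g_2,\ldots,g_K)$. Then $H(x)=1$, and thus $c\ge1$.

Hence $\ker\Delta$ contains an element $\lambda_K$ of mass $1$ and norm at most $1+\varepsilon$. It involves finitely many ordinals, which we embed in $\QQ$. Define $\lambda_{j-1}=\delta_1\lambda_j$. Deletions preserve mass and do not increase norms. Finally, if $\delta_i\lambda_j$ does not depend on $i$, then neither does $\delta_i\lambda_{j-1}=\delta_i\delta_1\lambda_j=\delta_1\delta_{i+1}\lambda_j$.
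\end{proof}

The \emph{entries} of a star or edge $s$ are the elements of $L$ that occur in it. They form a set $\en(s)$ of bounded size. Our definitions only compare entries, so they are respected by any map that is strictly increasing on the entries concerned.

Write $\St=\St(\QQ)$ and $\Ed=\Ed(\QQ)$. For a finite set $F\subset\QQ$, an \emph{$F$-type} is an orbit of the group of automorphisms of $(\QQ,<)$ that fix $F$ pointwise. The sets $\St/F$ and $\Ed/F$ of $F$-types are finite, and $\partial$ induces a map
\[\partial_F:\RR[\St/F]\to\RR[\Ed/F]\]
with a computable integer matrix. The $\emptyset$-types are called \emph{order types}, and they make sense over any linear order.

\begin{lemma}\label{lem:lift}
Let $u\in\RR[\St/F]$ be nonnegative with $\partial_Fu=0$, and let $\varepsilon>0$. There is $f\in\RR[\St]$, called a \emph{lift} of $u$, such that $\partial f=0$, $\|f^-\|\le\varepsilon$, and the restriction of $f$ to each $F$-type $t$ has mass $u(t)$ and vanishes if $u(t)=0$.
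\end{lemma}

\begin{proof}
The set $F$ cuts $\QQ$ into open intervals $I_0,\ldots,I_q$, each isomorphic to $\QQ$. Place in each of them a copy of the $\lambda_j$ of Lemma~\ref{lem:spread}, with $K$ bounding the numbers of entries and with norms at most $1+\eta$. The objects (stars or edges) of an $F$-type $t$ are parametrized by their entries outside $F$, that is, by a product $[I_0]^{j_0}\times\cdots\times[I_q]^{j_q}$. Let $J(t)=\lambda_{j_0}\otimes\cdots\otimes\lambda_{j_q}$, regarded as a function on these objects, and extend $J$ linearly.

The map that sends a star of type $t$ to its $i$th edge, or to the reverse of that edge, deletes a fixed set of coordinates. It therefore carries $J(t)$ to $J(t')$, where $t'$ is the type of the resulting edge. Hence $\partial J=J\partial_F$, and $f=Ju$ satisfies $\partial f=0$. Each $J(t)$ has mass $1$, so
\[2\|f^-\|=\|f\|-\|u\|\le\bigl((1+\eta)^{q+1}-1\bigr)\|u\|\;,\]
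and it suffices to take $\eta$ small.
\end{proof}

\section{Construction of the models}\label{sec:constr}

\paragraph{The balance game.}
For $s\in\St$ we abbreviate ``$\en(s)$-type'' to ``$s$-type''. The $s$-type of $s'$ carries the same information as the order type of the pair $(s,s')$. In particular, it determines whether $s'$ accepts a given demand of $s$. The star $s$ is alone in its $s$-type.

\begin{definition}
A \emph{reply} to $s$ is a nonnegative $u\in\RR[\St/\en(s)]$ such that $\partial_{\en(s)}u=0$, $u(\{s\})=1$, and each demand of $s$ is accepted by the stars of some type in $\supp u$.
\end{definition}

\begin{definition}
Let $U$ be a set of order types of stars. The positions of the game $\Gm(U)$ are the stars in $\St$ whose order types belong to $U$. At position $s_i$, Eve chooses a reply $u$ to $s_i$ such that all the types in $\supp u$ consist of positions, and she loses if there is none. Adam then chooses a star $s_{i+1}$ whose $s_i$-type is in $\supp u$.

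A \emph{descent} in an infinite play is a sequence $a_i\in\en(s_i)$, defined for all large $i$, such that $a_{i+1}\le a_i$ always and $a_{i+1}<a_i$ infinitely often. Eve wins the infinite plays that have no descent. The set $U$ is \emph{viable} if she has a winning strategy from every position of $\Gm(U)$.
\end{definition}

\begin{lemma}\label{lem:solve}
Whether Eve wins $\Gm(U)$ from $s$ depends only on the order type of $s$, and can be decided in time exponential in a polynomial of the total length of $\varphi_1,\ldots,\varphi_k$.
\end{lemma}

\begin{proof}
We may assume that $\Pi$ contains only $\un$ and the symbols that occur in the formulas. Then stars have polynomial size, and there are exponentially many order types of pairs of stars. Record a play as the word of the order types of the pairs $(s_i,s_{i+1})$. A B\"uchi automaton with polynomially many states recognizes the existence of a descent: it guesses the place of $a_i$ in $\en(s_i)$, and signals the strict decreases. Convert it into a deterministic parity automaton with exponentially many states and polynomially many priorities.

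Only the support of a reply affects the play. So we obtain a finite parity game, in which Eve moves from pairs formed by an order type and a state of the automaton. A winning strategy for either player in this game gives one in $\Gm(U)$, because every $s$-type can be realized. By determinacy the two games have the same winner.

To evaluate the controllable predecessor operator we must test whether $s$ has a reply supported in a given set of $s$-types. The nonnegative solutions of $\partial_{\en(s)}u=0$ supported in that set are closed under addition. Hence one of them has the largest support, which is found by solving one linear program for each type. A reply exists if and only if this support contains $\{s\}$ and meets all the demands of $s$. This takes exponential time. So does the evaluation of a nested fixed point of polynomial depth on a set of exponential size.
\end{proof}

For a weight $w$, let $\overline w\in\RR[\St/\emptyset]$ be obtained by summing $w$ over each order type. Note that the mass of $w$ and the vector $\pi(w)$ are linear functions of $\overline w$. Put
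\[C_U=\{u\in\RR[\St/\emptyset]\mid u\ge0,\ \partial_\emptyset u=0,\ \supp u=U\}\;.\]

\begin{lemma}\label{lem:viable}
If $w$ is a weight then $U=\supp\overline w$ is viable and $\overline w\in C_U$.
\end{lemma}

\begin{proof}
Eve maintains stars $\hat s_i\in\supp w$ such that $\hat s_0$ has the order type of $s_0$, and $(\hat s_i,\hat s_{i+1})$ has that of $(s_i,s_{i+1})$. Given $\hat s_i$, each star or edge $\hat o$ over $\omega_1$ determines an $s_i$-type, consisting of those $o$ for which $(s_i,o)$ has the order type of $(\hat s_i,\hat o)$. Eve pushes $w$ forward along this map and divides by $w(\hat s_i)$. All the sums converge absolutely, so the result has boundary zero, and it is a reply because $w$ is a weight. Any type in its support comes from a star of $\supp w$, which she can take as $\hat s_{i+1}$. A descent would give an infinite decreasing sequence of ordinals, so she wins. Pushing forward to order types gives $\partial_\emptyset\overline w=0$.
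\end{proof}

\paragraph{From strategies to weights.}
We now prove the converse, at first approximately.

\begin{lemma}\label{lem:approx}
If $U$ is viable, every $u\in C_U$ is a limit of vectors $\overline w$, where $w$ is a weight and $\supp\overline w\subset U$.
\end{lemma}

\begin{proof}
Fix winning strategies for Eve. She may replace any reply by another with the same support. Up to automorphisms there are finitely many stars and supports, so we may assume that all her replies have norm at most a constant $C$. Let $\varepsilon>0$.

\emph{The tree of repairs.} We build a finitely branching tree, treating its nodes in breadth-first order. Each node $z$ will carry a number $c_z>0$ and a function $f_z\in\RR[\St]$ such that
\[\partial f_z=0\;,\qquad\|f_z^-\|\le c_z/4\;.\]
Each node other than the root will also carry a star $s_z$. At the root we take $c_z=\varepsilon$ and let $f_z$ be a lift of $u$.

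Once $f_z$ is defined, give $z$ one child $y$ for each star $s_y\in\supp f_z$, omitting $s_z$ if $z$ is not the root. Choose the numbers $c_y>0$ so that
\begin{equation}\label{eq:repair}
f_z(s_y)+c_y>0\;,\qquad\sum_{y\text{ child of }z}c_y\le c_z/2\;.
\end{equation}
Inductively, the stars on the path to $y$ form a partial play that follows Eve's strategy. Let $f_y$ be $c_y$ times a lift of her next reply, where the negative part of the lift has norm at most $1/4$. Then
\[f_y(s_y)=c_y\;,\qquad\|f_y\|\le(C+1)c_y\;.\]
For any node $y$ let $F_y$ be the finite set of entries of the stars in $\supp f_y$. Applying to $f_y$ an automorphism that fixes $\en(s_y)$, we arrange that the elements of $F_y\setminus\en(s_y)$ have not been used at any earlier node. We say that they are \emph{born} at $y$. The entries used at the root are born there. By (\ref{eq:repair}), the sum of the $c_y$ over all the nodes other than the root is at most $\varepsilon$.

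\emph{Well-foundedness.} Write $b\prec a$ if $b<a$ and some $F_z$ contains both $a$ and $b$. We claim that $\prec$ is well founded. Let $B_z$ be the set of entries born at $z$ or at its descendants. An entry born at a node is used only at that node and its descendants, and it reaches a descendant through the stars on the path to it. Therefore, if $z$ is not the root,
\begin{equation}\label{eq:enter}
a\succ b,\quad a\notin B_z,\quad b\in B_z\qquad\text{imply}\qquad a\in\en(s_z)\;.
\end{equation}
Suppose that $a_0\succ a_1\succ\cdots$, and that this sequence eventually stays in $B_z$, as it does when $z$ is the root. Its terms are distinct, so it eventually avoids $F_z$, and then lies in the disjoint union of the sets $B_y$ of the children of $z$. Since $\en(s_y)\subset F_z$, it follows from (\ref{eq:enter}) that it eventually stays in a single $B_y$. We thus find an infinite branch $z_0,z_1,\ldots$ such that the sequence eventually stays in each $B_{z_i}$.

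These sets decrease and have empty intersection. So, for large $i$, there is a last index $n_i$ with $a_{n_i}\notin B_{z_i}$, and the $n_i$ are nondecreasing and unbounded. By (\ref{eq:enter}) we have $a_{n_i}\in\en(s_{z_i})$. This is a descent in a play that follows a winning strategy, a contradiction.

\emph{The weight.} The rank function $\rho$ of $\prec$ takes values in $\omega_1$ and is strictly increasing on each $F_z$. So it transports $f_z$ to a function $\rho f_z$ on $\St(\omega_1)$ with boundary zero. The series
\[w=\sum_z\rho f_z\]
converges in $\ell^1$, and hence $\partial w=0$. Regrouping its terms, and writing $y^-$ for the parent of $y$, we obtain
\[w=\sum_{y\text{ not the root}}\bigl(f_{y^-}(s_y)+c_y\bigr)\,\rho s_y\;.\]
By (\ref{eq:repair}), $w$ is nonnegative and its support consists of all the stars $\rho s_y$. Each demand of $s_y$ is accepted by some star in $\supp f_y$, because $f_y$ is a multiple of a lift of a reply. That star is $s_y$ or the star of a child of $y$, and $\rho$ preserves the acceptance. So $w$ is a weight. Finally, $\supp\overline w\subset U$ and $\|\overline w-u\|\le(C+1)\varepsilon$.
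\end{proof}

\begin{theorem}\label{thm:main}
Let $\varphi_1,\ldots,\varphi_k$ be closed formulas, and let $G$ be any groupoid of type $\IIone$. The following subsets of $[0,1]^k$ coincide:
\begin{enumerate}
\item the set of the vectors $(\tau(\varphi_1),\ldots,\tau(\varphi_k))$ of all the models on pmp groupoids;
\item the set of these vectors for the models on $G$ with $m(D)<\infty$;
\item the union, over the viable sets $U$, of the sets $\{\pi(u)\mid u\in C_U,\ \|u\|=1\}$.
\end{enumerate}
This set is convex, and it is a finite union of relatively open rational polytopes that can be computed from the formulas.
\end{theorem}

\begin{proof}
Let $U$ be viable, and let $V_U$ be the space of the solutions of $\partial_\emptyset u=0$ supported in $U$. Weights are closed under nonnegative linear combinations, so the vectors $\overline w$ that lie in $V_U$ form a convex set. By Lemma~\ref{lem:approx} its closure contains $C_U$, which is open in $V_U$. A convex set in a finite dimensional space contains the interior of its closure. Hence every element of $C_U$ is of the form $\overline w$.

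Together with Lemma~\ref{lem:viable}, this shows that the third set consists of the vectors $\pi(w)$ of the weights of mass $1$. The three sets now coincide by Propositions~\ref{prop:toweight} and~\ref{prop:tomodel}. Convexity follows from that of the set of weights, and the viable sets can be listed by Lemma~\ref{lem:solve}.
\end{proof}

\paragraph{The logic of type $\IIone$.}
Let $\Lambda_{\IIone}$ be the intersection of the logics of all the pmp groupoids. Let $\Lambda_{\rm K}$ and $\Lambda_{\rm fin}$ be the sets of formulas that hold at all the worlds of all the countable, respectively finite, Kripke structures.

\begin{theorem}\label{thm:logic}
If $G$ is of type $\IIone$ then $\Lambda(G)=\Lambda_{\IIone}$, and this logic is \textsc{ExpTime}-complete. If $G$ is properly infinite then $\Lambda(G)=\Lambda_{\rm K}$.
\end{theorem}

\begin{proof}
The first equality is contained in Theorem~\ref{thm:main}. For any principal $G$ we have $\Lambda_{\rm K}\subset\Lambda(G)$ by Lemma~\ref{lem:rank}(3), because each class is a countable Kripke structure. A finite pair groupoid with the uniform measure is pmp, and thus
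\begin{equation}\label{eq:between}
\Lambda_{\rm K}\subset\Lambda_{\IIone}\subset\Lambda_{\rm fin}\;.
\end{equation}

For the upper bound take $k=1$, and let $U_0$ be the set of order types from which Eve wins the game in which all the stars are positions. The winning condition ignores finite prefixes, so a winning strategy never leaves $U_0$. Hence $U_0$ is the largest viable set. For each order type in $U_0$ take a legal reply in $\Gm(U_0)$ and push it forward to order types. The sum of these vectors lies in $C_{U_0}$. By Theorem~\ref{thm:main}, it follows that $\varphi_1\notin\Lambda_{\IIone}$ if and only if some type in $U_0$ has $\ell_0(\varphi_1)=\infty$. Lemma~\ref{lem:solve} decides this in exponential time.

For the lower bound, CTL translates linearly into our language, it has the finite model property, and it is \textsc{ExpTime}-hard \cite{EH}. By (\ref{eq:between}) its validity problem reduces to $\Lambda_{\IIone}$.

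Finally, let $G$ be properly infinite, and let $\varphi$ fail in a countable Kripke structure $W$. Taking disjoint copies, we may suppose that $W$ is infinite. Identify $X$ with a product $X_0\times W$ so that each $\{x\}\times W$ lies in a class of $G$, and put a copy of the structure on each of these sets. Then $\varphi$ fails on a non-null set.
\end{proof}

In the next result $a$ denotes the accessibility relation of a Kripke frame, and $p$ ranges over its sets of worlds.

\begin{theorem}\label{thm:incomplete}
Both inclusions in (\ref{eq:between}) are strict. Moreover, $\Lambda_{\IIone}$ is Kripke incomplete: some formula outside $\Lambda_{\IIone}$ is valid on every Kripke frame that validates $\Lambda_{\IIone}$.
\end{theorem}

\begin{proof}
Let $\mathit{one}=\langle a\rangle\un\wedge\neg\langle a\rangle_2\un$, and put
\begin{align*}
\ray&=\neg\langle a^*\rangle p\wedge\AG(p\wedge\mathit{one}\wedge\neg\langle a^*\rangle_2\,p)\;,\\
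\canopy&=\AG(\mathit{one}\wedge\mu Z.[a^*]Z)\;.
\end{align*}
In a pmp model, let $B$ be the set of units that satisfy the second conjunct of $\ray$. The successor map is a measure preserving injection of $B$ into itself, so it is almost surjective. Its image misses the units that satisfy $\ray$. Hence $\neg\ray\in\Lambda_{\IIone}$.

Next, take the relation $x-y\in\QQ$ on $(0,1]$ with Lebesgue measure, and let $X_n=(2^{-n-1},2^{-n}]$. Let $a$ translate each of the two halves of $X_n$ onto $X_{n+1}$. Then $\canopy$ holds at every unit, so $\neg\canopy\notin\Lambda_{\IIone}$.

Suppose now that $\canopy$ holds at a world $x_0$ of a Kripke frame. The iterated successors $x_0,x_1,\ldots$ are distinct, since a cycle would give an infinite backward path. So the frame is infinite, and $\ray$ holds at $x_0$ when $p$ denotes $\{x_0,x_1,\ldots\}$. Thus $\neg\canopy$ is valid on all the finite frames, and on all the frames that validate $\neg\ray$. The natural numbers show that $\neg\ray\notin\Lambda_{\rm K}$.
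\end{proof}

\paragraph{The monadic theory of unimodular trees.}
MSO formulas about marked trees may use adjacency, the marks of vertices and directed edges, and quantifiers over arbitrary sets of vertices.

\begin{theorem}\label{thm:mso}
Let $\theta_1(x),\ldots,\theta_k(x)$ be MSO formulas. The set of the vectors
\[\bigl(\mathbb P[T\models\theta_1(o)],\ldots,\mathbb P[T\models\theta_k(o)]\bigr)\]
of all the unimodular random marked trees $(T,o)$ is convex, and it is a finite union of relatively open rational polytopes that can be computed from the formulas. Each of its points is attained by a tree of finite expected degree. In particular, it is decidable whether an MSO formula holds almost surely in every unimodular random marked tree.
\end{theorem}

\begin{proof}
Regard a marked tree as a network whose units are the vertices and whose other arrows are the directed edges. Given a root $o$, let $g_o$ be the unit at $o$, and for $y\ne o$ let $g_y$ be the edge from $y$ to its parent. The arrows $g_z$, for $z$ a child of $y$, are exactly the inverses of the non-units other than $g_y$ in the fibre of $g_y$. The marks of $y$ and of the two directed edges between $y$ and its parent are expressed at $g_y$ by $\exists_1(\un\wedge p)$, $\neg\un\wedge p$ and $\neg\un\wedge p^*$.

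With these marks as the label of $y$, the statement $\theta_i(o)$ is an MSO property of a rooted tree with labelled nodes. Apply Theorem~\ref{thm:wal}, and replace ``at least $n$ children satisfy $\psi$'' by $\exists'_n(\neg\un\wedge\psi^*)$ and its dual by $\forall'_n(\un\vee\psi^*)$. We obtain a closed formula $\varphi_i$ which, in every marked tree, holds at a unit $o$ if and only if $\theta_i(o)$ is true.

It remains to compare our set with that of Theorem~\ref{thm:main}. A unimodular tree is the component of a random point in a pmp model. By Lemma~\ref{lem:rank}(3), the event $\theta_i(o)$ is measurable for the completed measure and has probability $\tau(\varphi_i)$.

Conversely, every vector of traces is attained by a principal pmp model with $m(D)<\infty$. The universal cover of the component of a random point is a unimodular marked tree of finite expected degree. The covering map preserves marks, commutes with the involution, and is bijective on each fibre. So rankings pull back along it, and by Lemma~\ref{lem:rank} the root satisfies $\varphi_i$ with probability $\tau(\varphi_i)$.
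\end{proof}

\begin{corollary}
Let $\theta$ be an MSO sentence about subgraphs of the $d$-regular tree. The edge densities of the automorphism invariant percolations that satisfy $\theta$ almost surely form an interval, possibly empty, with rational endpoints. One can compute the endpoints and decide whether they are attained.
\end{corollary}

\begin{proof}
Regularity is a first-order property, and the edge density is the mean, over $1\le j\le d$, of the probability that the root has at least $j$ open edges. So the set in question is a rational linear image of a rational affine section of a set given by Theorem~\ref{thm:mso}.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a group with a fixed finite generating set. Consider the problem of whether an MSO formula about finitely coloured Cayley diagrams of $\Gamma$ holds at the identity almost surely, for every $\Gamma$-invariant random colouring. This problem is decidable if and only if $\Gamma$ is virtually free. In that case the vectors of probabilities form computable sets as in Theorem~\ref{thm:mso}.
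\end{corollary}

\begin{proof}
With one colour the problem contains the MSO theory of the Cayley diagram, which is undecidable unless $\Gamma$ is virtually free \cite{KL}. If $\Gamma$ is free, being its Cayley diagram is a first-order property of marked trees, and Theorem~\ref{thm:mso} applies.

In general let $\Gamma=Ht_1\sqcup\cdots\sqcup Ht_n$ with $H$ free. A colouring of $\Gamma$ is a colouring of $H$ by $n$-tuples. Right multiplication by a generator sends $ht_j$ to $hh't_{j'}$, where $h'\in H$ and $j'$ do not depend on $h$. Hence ``$\theta$ holds at $xt_j$'' translates into an MSO formula $\theta^j(x)$ over $H$. The $\Gamma$-invariant laws are exactly the averages of the translates by $t_1^{-1},\ldots,t_n^{-1}$ of $H$-invariant laws. Under such an average the probability of $\theta$ is the mean of those of the $\theta^j$, so the result follows from the free case.
\end{proof}

In particular, since membership in a sofic subshift is an MSO property, it is decidable whether a sofic subshift over a virtually free group carries an invariant probability measure.

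We have described $\Lambda_{\IIone}$ by a decision procedure, and we have not obtained a Hilbert style axiomatization of it. Nor do we know whether Theorem~\ref{thm:mso} extends to all the unimodular random graphs of a given tree-width.

\begin{thebibliography}{99}

\bibitem{AL} D.\ Aldous, R.\ Lyons, Processes on unimodular random networks, Electron.\ J.\ Probab.\ 12 (2007) 1454--1508.

\bibitem{BGM} N.\ Bezhanishvili, J.\ de Groot, L.S.\ Moss, Modal measurable logics via a modal Loomis--Sikorski representation theorem, arXiv:2606.31862.

\bibitem{Boj} M.\ Boja\'nczyk, Two-way alternating automata and finite models, in: ICALP 2002, Lecture Notes in Comput.\ Sci.\ 2380, Springer, 2002, pp.\ 833--844.

\bibitem{BKS} M.\ Boja\'nczyk, E.\ Kelmendi, M.\ Skrzypczak, MSO+$\nabla$ is undecidable, arXiv:1901.06900.

\bibitem{BLMV} P.A.\ Bonatti, C.\ Lutz, A.\ Murano, M.Y.\ Vardi, The complexity of enriched $\mu$-calculi, Log.\ Methods Comput.\ Sci.\ 4(3) (2008).

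\bibitem{Bowen} L.\ Bowen, Free groups in lattices, Geom.\ Topol.\ 13 (2009) 3021--3054.

\bibitem{EH} E.A.\ Emerson, J.Y.\ Halpern, Decision procedures and expressiveness in the temporal logic of branching time, J.\ Comput.\ System Sci.\ 30 (1985) 1--24.

\bibitem{ER} P.\ Erd\H os, R.\ Rado, A partition calculus in set theory, Bull.\ Amer.\ Math.\ Soc.\ 62 (1956) 427--489.

\bibitem{FM} J.\ Feldman, C.C.\ Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras I, II, Trans.\ Amer.\ Math.\ Soc.\ 234 (1977) 289--359.

\bibitem{FD} D.\ Fern\'andez-Duque, Absolute completeness of S4$_u$ for its measure-theoretic semantics, in: Advances in Modal Logic 8, College Publications, 2010.

\bibitem{GHL} A.\ Ghosh, P.\ Hofman, S.\ Lasota, Orbit-finite linear programming, arXiv:2302.00802.

\bibitem{GTW} E.\ Gr\"adel, W.\ Thomas, T.\ Wilke (eds.), Automata, Logics, and Infinite Games, Lecture Notes in Comput.\ Sci.\ 2500, Springer, 2002.

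\bibitem{Hag} O.\ H\"aggstr\"om, Infinite clusters in dependent automorphism invariant percolation on trees, Ann.\ Probab.\ 25 (1997) 1423--1436.

\bibitem{Hol} W.H.\ Holliday, Possibility frames and forcing for modal logic, arXiv:2501.11768.

\bibitem{JL} D.\ Janin, G.\ Lenzi, On the relationship between monadic and weak monadic second order logic on arbitrary trees, with applications to the mu-calculus, Fund.\ Inform.\ 61 (2004) 247--265.

\bibitem{KL} D.\ Kuske, M.\ Lohrey, Logical aspects of Cayley-graphs: the group case, Ann.\ Pure Appl.\ Logic 131 (2005) 263--286.

\bibitem{Lando} T.\ Lando, Completeness of S4 for the Lebesgue measure algebra, J.\ Philos.\ Logic 41 (2012) 287--316.

\bibitem{LJB} C.S.\ Lee, N.D.\ Jones, A.M.\ Ben-Amram, The size-change principle for program termination, in: POPL 2001, ACM, pp.\ 81--92.

\bibitem{MR} S.\ Marcelino, P.\ Resende, An algebraic generalization of Kripke structures, Math.\ Proc.\ Cambridge Philos.\ Soc.\ 145 (2008) 549--577.

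\bibitem{Moore} J.T.\ Moore, Amenability and Ramsey theory, Fund.\ Math.\ 220 (2013) 263--280.

\bibitem{NPS} D.\ Niwi\'nski, P.\ Parys, M.\ Skrzypczak, On the computability of measures of regular sets of infinite trees, arXiv:2304.12158.

\bibitem{Pit} N.\ Piterman, From nondeterministic B\"uchi and Streett automata to deterministic parity automata, Log.\ Methods Comput.\ Sci.\ 3(3) (2007).

\bibitem{PH} I.\ Pratt-Hartmann, Complexity of the guarded two-variable fragment with counting quantifiers, J.\ Logic Comput.\ 17 (2007) 133--155.

\bibitem{Rabin} M.O.\ Rabin, Decidability of second-order theories and automata on infinite trees, Trans.\ Amer.\ Math.\ Soc.\ 141 (1969) 1--35.

\bibitem{Res} P.\ Resende, \'Etale groupoids and their quantales, Adv.\ Math.\ 208 (2007) 147--209.

\bibitem{SE} R.S.\ Streett, E.A.\ Emerson, An automata theoretic decision procedure for the propositional mu-calculus, Inform.\ and Comput.\ 81 (1989) 249--264.

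\bibitem{Wal} I.\ Walukiewicz, Monadic second-order logic on tree-like structures, Theoret.\ Comput.\ Sci.\ 275 (2002) 311--346.

\end{thebibliography}

\end{document}
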